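\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\nn}{{\mathbb N}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\ttt}{{\mathbb T}}
\newcommand{\Lk}{{\mathrm{Lk}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Ext}{{\mathrm{Ext}}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\om}{^{(\omega)}}
\newcommand{\aug}{\widetilde{C}}

\title{Dualizing modules that are not free abelian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the dualizing module of a duality group need not be free
abelian.  For each $n\geq 3$ we give a counterexample that is the
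fundamental group of a compact non-positively curved cubical
$n$-complex.  More generally, we show that every countable abelian
group is a direct summand of $H^n(G;\zz G)$ for some group $G$ of type
$FP$, and that every countable torsion-free abelian group is a direct
summand of the dualizing module of an $n$-dimensional duality group.
\end{abstract}

\section{Introduction}

A group $G$ of type $FP$ is an $n$-dimensional duality group if there
is a module $D$ for which there are natural isomorphisms
$H^k(G;V)\cong H_{n-k}(G;D\otimes V)$, for all $k$ and all $\zz
G$-modules $V$.  These groups were introduced by Bieri and
Eckmann~\cite{BE}.  The dualizing module $D$ is isomorphic to
$H^n(G;\zz G)$, and its underlying abelian group is countable and
torsion-free.

In the familiar examples $D$ is free abelian.  It is infinite cyclic
for the fundamental group of a closed aspherical manifold, and it is
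the top reduced homology group of a wedge of spheres for torsion-free
arithmetic groups~\cite{BS} and for torsion-free finite-index
subgroups of mapping class groups~\cite{harer}.  Freeness of $D$ is
also the hypothesis needed for inverse duality~\cite{bieri}.  It is an
old question whether this hypothesis is always satisfied.

The question has a topological counterpart.  Geoghegan and Mihalik
showed that for a group $G$ with a finite classifying space, the
quotient of $H^n(G;\zz G)$ by its torsion subgroup is free abelian
exactly when the $(n-1)$st homology at infinity of $G$ is
semistable~\cite{GM,geoghegan}.  Bestvina and Mess found a group for
which $H^3(G;\zz G)$ contains torsion~\cite{BeMe}.  Cohomology with
group ring coefficients has since been calculated for Coxeter
groups~\cite{davis}, for right-angled Artin groups~\cite{JM}, for
Bestvina--Brady groups of type $FP$~\cite{DO} and for Leary's
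generalizations of them~\cite{leary}.  Each answer is built from
direct sums of finitely generated abelian groups.  We know of no
earlier example of a group of type $FP$ for which some $H^n(G;\zz G)$
fails to be free abelian modulo torsion.

We show that freeness fails for every $n\geq 3$.  For an abelian group
$B$, write $B\om$ for the direct sum of a countably infinite family of
copies of $B$.

\begin{theorem}\label{thma}
For all $m\geq 2$ and $n\geq 3$ there is a compact non-positively
curved cubical $n$-complex whose fundamental group is an
$n$-dimensional duality group, with dualizing module isomorphic as an
abelian group to $\zz[1/m]\om\oplus\zz\om$.
\end{theorem}

For $n=3$ the group is an HNN-extension of a right-angled Artin group,
and its second homology at infinity is not semistable
(Corollary~\ref{corsemi}).  Our second result shows that the two known
restrictions on $D$ are the only restrictions on its direct summands.

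\begin{theorem}\label{thmb}
Let $B$ be a countable abelian group and let $n\geq 3$.  There is a
group $G$ of type $FP$ such that $H^k(G;\zz G)=0$ for $k\neq n$ and
\[H^n(G;\zz G)\cong B\om\oplus\zz\om\]
as abelian groups.  In particular, an abelian group is a direct
summand of the dualizing module of some $n$-dimensional duality group
if and only if it is countable and torsion-free.
\end{theorem}

As $B$ ranges over the subrings of $\qq$, the groups
$B\om\oplus\zz\om$ are pairwise non-isomorphic.  Theorem~\ref{thmb}
therefore requires uncountably many groups of type $FP$, and it would
be false if $G$ had to be finitely presented.  For groups such as
$\qq$ and $\qq/\zz$ we can recover finite presentability, at the cost
of finite dimension.

\begin{theorem}\label{thmc}
Every recursively presented abelian group is a direct summand of
$H^3(G;\zz G)$ for some group $G$ of type $F_\infty$.
\end{theorem}

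The proofs rest on Leary's construction of uncountably many groups of
type $FP$~\cite{leary}.  Leary takes branched covers of the cubical
complexes of Bestvina and Brady~\cite{BB}, replacing the link of a
vertex by a covering space of that link, and observes that this can be
done at an arbitrary set of heights.  We use both parts of this idea.
First we branch a Salvetti complex using a cover of the link that is
far from acyclic.  The compactly supported cohomology of the new link
then appears in the cohomology of the group of deck transformations,
and this allows us to prescribe a finitely presented module.  Secondly
we use the arbitrary set of heights to write the relations of an
arbitrary abelian group into such a module.

Several other ideas are borrowed.  The calculation in
Section~\ref{seccohom} adapts those of Davis, Jensen--Meier and
Davis--Okun~\cite{davis,JM,DO}, and the local condition on links is
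the one found by Brady and Meier for Artin groups~\cite{BrMe}.
Section~\ref{secmodule} is a linear version of Higman's method of
benign subgroups~\cite{higman}, which Leary combined with branched
covers in~\cite{learysub}.  Realization theorems for ordinary homology
were proved by Baumslag, Dyer and Miller~\cite{BDM}.  Higman's theorem
has recently been extended to higher finiteness properties by
Bartholdi and Mikhailov~\cite{BM} and by OpenAI~\cite{OAI}.  Those
results do not bound cohomological dimension, and so do not yield
duality groups.  We use~\cite{OAI} only for Theorem~\ref{thmc}.

Section~\ref{secback} fixes homological conventions.
Sections~\ref{secbranch}--\ref{secreal} define the groups, calculate
their cohomology and realize modules, and Section~\ref{seccube} proves
Theorem~\ref{thma}.  Section~\ref{seclevel} applies Morse theory to
Leary's complexes.  Sections~\ref{secgrid} and~\ref{secmodule} encode
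an abelian group in a module, and complete the proofs of
Theorems~\ref{thmb} and~\ref{thmc}.  Section~\ref{secclose} describes
what remains open, notably the case $n=2$.

\section{Homological preliminaries}\label{secback}

Modules are left modules unless we say otherwise, and
$\nn=\{0,1,2,\ldots\}$.  We use two standard facts.  The first is the
criterion of Bieri and Eckmann; see~\cite[VIII.10.1]{brown}.

\begin{theorem}\label{thmbe}
A group $G$ of type $FP$ is an $n$-dimensional duality group if and
only if $H^k(G;\zz G)=0$ for $k\neq n$ and $H^n(G;\zz G)$ is
torsion-free.
\end{theorem}

The second is that a group acting on a contractible CW-complex with
finitely many orbits of cells is of type $FP$ (resp.~$F_\infty$)
whenever all the cell stabilizers are, provided that each stabilizer
fixes its cell pointwise~\cite{brown,browncrit}.

The K\"unneth formula shows that replacing a group $G$ of type $FP$ by
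$G\times\zz$ raises the degrees of the groups $H^k(G;\zz G)$ by one
and leaves their isomorphism types unchanged.  Hence it suffices to
prove Theorems \ref{thma}~and~\ref{thmb} for $n=3$.

For a bounded chain complex $C$ of $\zz G$-modules, let
$\Ext^*_G(C,V)$ be the cohomology of $\Hom_G(P,V)$, where
$P\rightarrow C$ is a projective resolution.  These groups are
invariant under quasi-isomorphisms of $C$, and a short exact sequence
of complexes induces a long exact sequence.  For a complex $C$ of
modules over a subgroup $H$, one has $\Ext^*_G(\zz G\otimes_H
C,V)\cong\Ext^*_H(C,V)$.

Write $\aug(Y)$ for the augmented cellular chain complex of a
CW-complex $Y$, which has a copy of $\zz$ in degree $-1$.  If $Y$ is a
finite-dimensional $Q$-CW-complex, define
\[H^k(Q,Y;V)=\Ext_Q^{k-1}(\aug(Y),V).\]
This is the equivariant cohomology of the cone on $Y$ relative to $Y$,
and it depends only on the $Q$-homotopy type of $Y$.

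\section{Branched covers of Salvetti complexes}\label{secbranch}

For a flag complex $L$, the right-angled Artin group $A_L$ is
generated by the vertices of $L$, with the relations that adjacent
vertices commute.  Its Salvetti complex is denoted by $\ttt_L$.  A
simplex $\sigma$ with $|\sigma|$ vertices generates a subgroup
$A_\sigma\cong\zz^{|\sigma|}$.  We allow the empty simplex, for which
$A_\emptyset=1$ and $\Lk(\emptyset)=L$.

\begin{definition}
Let $Q$ be a countably infinite group.  A $Q$-complex $L$ is
\emph{admissible} if it is a connected 2-dimensional flag complex such
that
\begin{itemize}
\item $Q$ permutes the non-empty simplices freely, with finitely many
orbits;
\item every edge lies in a triangle, and every vertex has a connected
link.
\end{itemize}
For such an $L$, define $\Gamma_L=A_L\rtimes Q$, where $Q$ acts by
permuting the generators of $A_L$.
\end{definition}

An admissible complex is locally finite.  The second condition says
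that $L$ has no local cut points.  If $L/Q$ is a flag complex, then
$\Gamma_L$ is the group of deck transformations of a branched covering
of $\ttt_{L/Q}$ by the universal cover of $\ttt_L$, with branching
only at the vertices.  The case in which $L$ is the universal cover of
$L/Q$ occurs in the proof of~\cite[Corollary~10.5]{leary}.

It is convenient to replace this branched cover by its poset of
sheets.  Let $\Phi$ be the realization of the poset of cosets
$aA_\sigma$, where $a\in A_L$ and $\sigma$ is a possibly empty simplex
of $L$.  This is the modified Deligne complex of $A_L$.  For finite
flag complexes it is contractible by a theorem of Charney and
Davis~\cite{CD}.  The same holds for $L$, because $\Phi$ is the
directed union of the corresponding complexes for the finite full
subcomplexes of $L$.

The group $\Gamma_L$ acts on $\Phi$, with $A_L$ acting by
multiplication and $Q$ by conjugation.  Every simplex is a translate
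of one of the form $A_{\sigma_0}<\cdots<A_{\sigma_j}$.  The stabilizer
of this simplex is $Q$ if $\sigma_j=\emptyset$, and is $A_{\sigma_0}$
otherwise.  There are finitely many orbits of simplices, so we obtain
the following.

\begin{proposition}\label{propfinite}
If $Q$ is of type $FP$ (resp.~$F_\infty$), then so is $\Gamma_L$.\qed
\end{proposition}

\section{The cohomology of $\Gamma_L$}\label{seccohom}

\begin{theorem}\label{thmcohom}
Let $L$ be an admissible $Q$-complex and let $\Gamma=\Gamma_L$.  Then
$H^3(\Gamma;\zz\Gamma)$ is the direct sum of $H^3(Q,L;\zz\Gamma)$ and
a free abelian group.  If $H^k(Q,L;\zz\Gamma)=0$ for all $k\neq 3$,
then $H^k(\Gamma;\zz\Gamma)=0$ for all $k\neq 3$, and the free summand
is $\zz\om$.
\end{theorem}

\begin{proof}
Let $\Phi_r$ be the full subcomplex of $\Phi$ on the cosets
$aA_\sigma$ with $|\sigma|\geq r$, so that
\[\Phi=\Phi_0\supseteq\Phi_1\supseteq\Phi_2\supseteq\Phi_3
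\supseteq\Phi_4=\emptyset.\]
For a pair of invariant subcomplexes, write $h^k(-,-)$ for
$\Ext^k_\Gamma(C(-,-),\zz\Gamma)$.  As $\Phi$ is contractible,
$h^k(\Phi)=H^k(\Gamma;\zz\Gamma)$.

A $j$-simplex in $\Phi_r$ but not in $\Phi_{r+1}$ is determined by its
least vertex $aA_\sigma$, where $|\sigma|=r$, together with a chain
$\sigma<\sigma_1<\cdots<\sigma_j$.  Such a chain is a $(j-1)$-simplex
of the barycentric subdivision of $\Lk(\sigma)$.  The face obtained by
omitting the least vertex lies in $\Phi_{r+1}$.  Hence
$C(\Phi_r,\Phi_{r+1})$ is a direct sum of complexes induced from the
vertex stabilizers $\Gamma_\sigma$, and
\[h^k(\Phi_r,\Phi_{r+1})\cong\bigoplus_\sigma
\Ext^{k-1}_{\Gamma_\sigma}\bigl(\aug(\Lk(\sigma)),\zz\Gamma\bigr).\]
Here $\sigma$ runs over representatives of the finitely many
$Q$-orbits of simplices with $r$ vertices.  For $r=0$ we have
$\Gamma_\emptyset=Q$, so that
$h^k(\Phi,\Phi_1)=H^k(Q,L;\zz\Gamma)$.

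For $r\geq 1$ the stabilizer $\Gamma_\sigma=A_\sigma\cong\zz^r$ acts
trivially on $\aug(\Lk(\sigma))$.  The link is a finite connected
graph if $r=1$, a non-empty finite set if $r=2$, and empty if $r=3$.
In each case $\aug(\Lk(\sigma))$ is chain homotopy equivalent to a
finitely generated free abelian group concentrated in degree $2-r$.
The summand indexed by $\sigma$ is therefore a finite sum of copies of
$H^{k-3+r}(A_\sigma;\zz\Gamma)$.  By Poincar\'e duality for $\zz^r$
this group vanishes for $k\neq 3$, and for $k=3$ it is the free
abelian group $\zz[A_\sigma\backslash\Gamma]$.

It follows that $h^k(\Phi_1)=0$ for $k\neq 3$, and that $h^3(\Phi_1)$
is free abelian.  Its rank is countably infinite, since $L$ contains a
triangle $\sigma$ and $A_\sigma$ has infinite index in the countable
group $\Gamma$.  The long exact sequence of the pair $(\Phi,\Phi_1)$
contains
\[0\rightarrow H^3(Q,L;\zz\Gamma)\rightarrow H^3(\Gamma;\zz\Gamma)
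\rightarrow h^3(\Phi_1)\rightarrow H^4(Q,L;\zz\Gamma).\]
The image of $H^3(\Gamma;\zz\Gamma)$ in $h^3(\Phi_1)$ is free abelian,
which gives the splitting.  The last assertion follows from the same
long exact sequence.
\end{proof}

\section{Realizing modules}\label{secreal}

\begin{proposition}\label{propreal}
Let the infinite group $Q$ act freely and cocompactly on a connected
CW-complex $X$.  Let $\beta:(\zz Q)^p\rightarrow(\zz Q)^q$ be a
homomorphism with cokernel $M$, where $q\geq 1$.  There is an
admissible $Q$-complex $L$ such that, for $\Gamma=\Gamma_L$,
\[H^k(Q,L;\zz\Gamma)\cong H^k(Q,X^{(2)};\zz\Gamma)\oplus
\begin{cases}(\ker\beta)\om&\hbox{if $k=2$,}\\
M\om&\hbox{if $k=3$,}\\ 0&\hbox{otherwise}\end{cases}\]
as abelian groups.
\end{proposition}

\begin{proof}
Using inversion in $Q$, view $\beta$ as a map of right modules.  It is
then obtained by applying $\Hom_Q(-,\zz Q)$ to a map of free left
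modules $d:E_2\rightarrow E_1$, where $E_1$ has rank $p$ and $E_2$ has
rank $q$.  Let $E$ be this two-term complex, in degrees $2$ and $1$.

Attach $p$ free orbits of loops at vertices of the 2-skeleton
$X^{(2)}$, and identify the module of 1-chains spanned by these loops
with $E_1$.  Every element of $E_1$ is a 1-cycle in a connected graph,
and so is represented by a closed edge path.  For each basis element
$e$ of $E_2$, attach a free orbit of 2-cells along a closed path that
represents $d(e)$.  The result is a connected free cocompact
$Q$-complex $Y$ with
\[\aug(Y)=\aug(X^{(2)})\oplus E.\]

The finite 2-complex $Y/Q$ is homotopy equivalent to a finite
simplicial 2-complex, which becomes a flag complex after barycentric
subdivision.  By~\cite[Lemma~6.3]{leary}, this in turn is homotopy
equivalent to a finite 2-dimensional flag complex without local cut
points; one attaches a cylinder along the 1-skeleton.  Let $L$ be the
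regular cover of this last complex that corresponds to $Y\rightarrow
Y/Q$.  Being flag and having no local cut points both pass to covering
spaces.  Thus $L$ is admissible and is $Q$-homotopy equivalent to $Y$.

Finally, $\zz\Gamma$ is a free $\zz Q$-module of countably infinite
rank, and the modules $E_i$ are finitely generated.  So
$\Hom_Q(E,\zz\Gamma)$ is a direct sum of countably many copies of
$\beta$, placed in degrees $1$ and $2$.  The degree shift in the
definition of $H^k(Q,L;-)$ gives the formula.
\end{proof}

\begin{corollary}\label{correal}
Suppose that the infinite group $Q$ acts freely and cocompactly on an
acyclic CW-complex $X$ of dimension at most three, and that there is
an exact sequence
\[0\rightarrow(\zz Q)^p\rightarrow(\zz Q)^q\rightarrow M\rightarrow
0\]
with $q\geq 1$.  Then there is an admissible $L$ such that
$\Gamma=\Gamma_L$ is of type $FP$, $H^k(\Gamma;\zz\Gamma)=0$ for
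$k\neq 3$, and $H^3(\Gamma;\zz\Gamma)\cong M\om\oplus\zz\om$.
\end{corollary}

\begin{proof}
The chain complex of $X$ shows that $Q$ is of type $FP$, and hence so
is $\Gamma$.  The only homology of $\aug(X^{(2)})$ is in degree two,
where it is isomorphic to the finitely generated free module $C_3(X)$.
Therefore $H^k(Q,X^{(2)};\zz\Gamma)$ vanishes for $k\neq 3$, and for
$k=3$ it is the countable free abelian group
$\Hom_Q(C_3(X),\zz\Gamma)$.  Now apply Proposition~\ref{propreal} and
Theorem~\ref{thmcohom}.
\end{proof}

\section{A cubical example}\label{seccube}

\begin{proof}[Proof of Theorem~\ref{thma}]
Let $T$ be the mapping torus of the map $z\mapsto z^m$ of the circle.
This space has no local cut points.  Triangulate it so that the circle
along which the mapping cylinder is glued to itself is a subcomplex,
and pass to the barycentric subdivision.  Let $L$ be the infinite
cyclic cover of $T$, with group of deck transformations $Q=\langle
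t\rangle$.  Then $L$ is admissible.

The space $T$ is also the presentation complex for $\langle
a,t:tat^{-1}=a^m\rangle$.  In this cell structure, $L$ is obtained from
the line $X=\rr$ by attaching one orbit of loops $a$ and one orbit of
2-cells, with boundary $(t-m)a$.  Thus $L$ has the form considered in
the proof of Proposition~\ref{propreal}, with $\beta$ injective and
\[M\cong\zz[t,t^{-1}]/(t-m)\cong\zz[1/m]\]
as an abelian group.  The proof of Corollary~\ref{correal} and
Theorem~\ref{thmbe} show that $\Gamma_L$ is a 3-dimensional duality
group with dualizing module $\zz[1/m]\om\oplus\zz\om$.

It remains to find the cubical complex.  The complex $L$ is the union
of the translates of a copy $L_0$ of the mapping cylinder, whose ends
are disjoint circles $C$ and $tC$.  All three are full subcomplexes of
$L$, because we took a barycentric subdivision.  Comparing
presentations shows that $\Gamma_L$ is the HNN-extension of $A_{L_0}$
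in which $t$ conjugates $A_C$ to $A_{tC}$.  The inclusions of $\ttt_C$
and $\ttt_{tC}$ in $\ttt_{L_0}$ are local isometries.  Attaching
$\ttt_C\times[0,1]$ to $\ttt_{L_0}$ along these two maps gives a
compact non-positively curved cubical 3-complex with fundamental group
$\Gamma_L$~\cite[II.11]{BH}.  For $n>3$, take its product with an
$(n-3)$-torus.
\end{proof}

An inverse sequence of groups is \emph{semistable} if, for each term,
the images of the later terms in it are eventually constant.  The next
argument is that of~\cite{GM}.

\begin{corollary}\label{corsemi}
Let $Z$ be the universal cover of the cubical 3-complex above, and let
$U_1\supseteq U_2\supseteq\cdots$ be the complements of an exhaustion
of $Z$ by finite subcomplexes.  The inverse sequence $H_2(U_i;\zz)$ is
not semistable.
\end{corollary}

\begin{proof}
Since $Z$ is contractible, the homology groups of each $U_i$ are
finitely generated, and the dualizing module $H^3_c(Z)$ is the direct
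limit of the groups $H^2(U_i)$.  This limit is torsion-free, so by the
universal coefficient theorem it equals the direct limit of the groups
$\Hom(H_2(U_i),\zz)$.  If the sequence were semistable, we could
replace each $H_2(U_i)$ by its stable image, and so assume that the
bonding maps are surjective.  Their duals would be split injections of
free abelian groups.  The limit would then be free abelian, whereas it
contains $\zz[1/m]$.
\end{proof}

\section{Cycles in level sets}\label{seclevel}

Fix a finite flag 2-complex $K$ that is acyclic and aspherical but not
simply connected.  A flag triangulation of the presentation complex of
Higman's group will do~\cite[Section~2]{leary}.  Let
$C=(a_1,\ldots,a_l)$ be a shortest homotopically non-trivial edge loop
in $K$.  Since $K$ is flag, $l\geq 4$.  By minimality $C$ is embedded
and has no chords, so it is a full subcomplex.  The group $\pi_1(K)$
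is torsion-free, so the preimage of $C$ in the universal cover
$\widetilde K$ is a disjoint union of lines.

Let $0\in S\subseteq\nn$, and write $G(S)$ for Leary's group $G_K(S)$.
The next statement collects what we need from~\cite{leary}, namely
Theorems 1.2,~9.1 and~14.1, Corollary~9.2, Propositions 10.1 and~12.1,
and Lemma~14.3.

\begin{theorem}[Leary]\label{thmleary}
The group $G(S)$ acts on a 3-dimensional CAT(0) cubical complex
$X^{(S)}$, which is a branched cover of $\ttt_K$, preserving a Morse
function $f:X^{(S)}\rightarrow\rr$.  The following hold.
\begin{enumerate}
\item The ascending and descending links of a vertex of height $m$ are
copies of $K$ if $m\in S$, and of $\widetilde K$ otherwise.  For $m\in
S$, the vertices of height $m$ form a single free orbit.
\item The level set $f^{-1}(0)$ is an acyclic 2-complex on which
$G(S)$ acts freely and cocompactly.  Its 1-skeleton is the Cayley
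graph of $G(S)$ for a generating set indexed by the edges of $K$.
\item For $m\in S-\{0\}$, a path in this Cayley graph labelled
$r_m=a_1^ma_2^m\cdots a_l^m$ is closed.  It is the shadow of the loop
$C$ in the descending link of some vertex $v$ of height $m$.  That is,
it bounds a disc with highest point $v$, made of $l$ flat triangles,
one in each of the sheets through $v$ that correspond to the edges
of~$C$.
\item If $S$ is recursively enumerable, then $G(S)$ is recursively
presented.
\end{enumerate}
\end{theorem}

For $G=G(S)$, let $\epsilon_1,\ldots,\epsilon_l$ be the basis of $(\zz
G)^l$, and define $\partial:(\zz G)^l\rightarrow\zz G$ by
$\partial\epsilon_i=a_i-1$.  This is the cellular chain complex of the
subgraph of the Cayley graph formed by the edges labelled
$a_1,\ldots,a_l$.  The loop $r_m$ based at the identity gives the
cycle
\[\rho_m=\sum_{i=1}^l a_1^m\cdots a_{i-1}^m
(1+a_i+\cdots+a_i^{m-1})\,\epsilon_i.\]

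\begin{lemma}\label{lemcycles}
The elements $a_1$ and $a_2$ freely generate a free subgroup of
$G(S)$.  The kernel of $\partial$ is a free $\zz G(S)$-module with
basis $\{\rho_m: m\in S-\{0\}\}$.
\end{lemma}

\begin{proof}
Let $J$ be either $C$ or the path formed by $a_1$ and $a_2$.  Both are
full subcomplexes of $K$.  Let $Z$ be the preimage of $\ttt_J$ in
$X^{(S)}$.  The link of each vertex in $Z$ is a full subcomplex of its
link in $X^{(S)}$.  Hence each component of $Z$ is convex, and so is
contractible.

Put $Z_m=Z\cap f^{-1}([-m,m])$.  Then $Z_0$ is the subgraph of the
Cayley graph formed by all the vertices and the edges labelled by
edges of $J$.  Since $H_1(Z)=H_2(Z)=0$, the boundary map
$H_2(Z,Z_0)\rightarrow H_1(Z_0)$ is an isomorphism.  By
Bestvina--Brady Morse theory~\cite{BB}, for $m\geq 1$ we have
\[H_k(Z_m,Z_{m-1})\cong\bigoplus_{|f(v)|=m}\widetilde
H_{k-1}(\Lambda_v).\]
Here $\Lambda_v$ is the descending link of $v$ in $Z$ if $f(v)>0$, and
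the ascending link if $f(v)<0$.  It is a copy of $J$ if $f(v)\in S$,
and a copy of the preimage of $J$ in $\widetilde K$ otherwise.

If $J$ is the path, every $\Lambda_v$ is a forest, so $H_2(Z,Z_0)=0$.
Thus $Z_0$ is a forest, which proves the first claim.

If $J=C$, then $\Lambda_v$ is a circle when $f(v)\in S$ and a union of
lines otherwise.  In particular $H_3(Z_m,Z_{m-1})=0$, and we have
exact sequences
\[0\rightarrow H_2(Z_{m-1},Z_0)\rightarrow H_2(Z_m,Z_0)\rightarrow
H_2(Z_m,Z_{m-1}).\]
The last group is zero for $m\notin S$.  For $m\in S$ it is free
abelian on the vertices $v$ of height $m$.  The disc in
Theorem~\ref{thmleary}(3) with highest point $v$ is a relative cycle
in $(Z_m,Z_0)$, and it maps to the generator indexed by $v$.  By
induction on $m$, these discs form a basis for $H_2(Z,Z_0)$.  Their
boundaries therefore form a basis for $H_1(Z_0)=\ker\partial$.  By
Theorem~\ref{thmleary}(1), these boundaries are the elements $g\rho_m$
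for $g\in G(S)$ and $m\in S-\{0\}$, each occurring once.
\end{proof}

\section{Presentations for abelian groups}\label{secgrid}

We next show that any countable abelian group can be presented by
placing five fixed patterns at chosen points of a square grid.  Let
$V$ be the free abelian group with basis $y_{ij}$, $z_{ij}$ for
$(i,j)\in\nn^2$, and define
\begin{align*}
e_1(i,j)&=y_{i,j+1}-y_{ij},\\
e_r(i,j)&=z_{i+1,j}-z_{ij}-(r-3)\,y_{ij}\qquad(r=2,3,4),\\
e_5(i,j)&=z_{ij}.
\end{align*}
Given subsets $\Sigma_1,\ldots,\Sigma_5$ of $\nn^2$, call the elements
$e_r(i,j)$ with $(i,j)\in\Sigma_r$ the \emph{relators}.

\begin{lemma}\label{lemgrid}
Let $B$ be a countable abelian group.  The sets $\Sigma_r$ can be
chosen so that the relators are linearly independent and the quotient
of $V$ by the relators is isomorphic to $B$.  If $B$ is recursively
presented, there is also a choice of recursive sets $\Sigma_r$ for
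which the quotient is $B$, with no claim of independence.
\end{lemma}

\begin{proof}
Take a presentation of $B$ with generators $b_k$ for $k\in\nn$, and
with linearly independent relations.  Replace each $b_k$ by generators
$b_{k,0},b_{k,1},\ldots$, and add the relations $b_{k,h+1}-b_{k,h}$.
In each of the old relations, replace a term $\pm c\,b_k$ with $c>0$
by $\pm(b_{k,1}+\cdots+b_{k,c})$.  After renumbering, this gives a
presentation of $B$ with generators $x_i$ for $i\in\nn$ and linearly
independent relations
\[\sum_{i<N_j}c_{ij}x_i\qquad(j\in\nn),\]
where $N_j\geq 1$ and $c_{ij}\in\{-1,0,1\}$.  Put $c_{ij}=0$ for
$i\geq N_j$, and define
\[\Sigma_1=\nn^2,\qquad \Sigma_r=\{(i,j):c_{ij}=r-3\}\quad(r=2,3,4),
\qquad \Sigma_5=\{(i,j): i=0\hbox{ or }i=N_j\}.\]

Leave aside the relators $z_{N_j,j}$.  The other relators, together
with the elements $y_{i0}$, form a basis of $V$, since they determine
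each $y_{i,j+1}$ from $y_{ij}$ and each $z_{i+1,j}$ from $z_{ij}$ and
$y_{ij}$.  Modulo those other relators,
$z_{N_j,j}\equiv\sum_{i<N_j}c_{ij}\,y_{i0}$.  This proves the first
claim.  For the second, start instead from a computable list of
relations for $B$.  Then $c_{ij}$ and $N_j$ are computable.
\end{proof}

\section{A finitely presented module}\label{secmodule}

Fix subsets $\Sigma_1,\ldots,\Sigma_5$ of $\nn^2$, and let $B$ be the
quotient of $V$ by the relators.  We construct a group $Q$ and a
finitely presented $\zz Q$-module that contains $B$ as a direct
summand of its underlying abelian group.

Let $F$ be the free group on $a$ and $b$, and let
\[H=\langle a,b,s,t\,:\,sas^{-1}=a^2,\ sbs^{-1}=b^2,\ tat^{-1}=a^3,\
tbt^{-1}=b^3,\ st=ts\rangle.\]
The group $H$ is obtained from $F$ by two successive ascending
HNN-extensions along injective endomorphisms.  So $F$ embeds in $H$,
and an iterated mapping torus is a finite 3-dimensional classifying
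space for $H$.  Write $u_m=a^mb^m$ and $g_{ij}=s^it^j$.  For
$(i,j)\in\nn^2$ we have
\begin{equation}\label{eqconj}
(u_1-1)\,g_{ij}^{-1}=g_{ij}^{-1}(u_m-1),\qquad\hbox{where }m=2^i3^j.
\end{equation}

\begin{lemma}\label{lemfree}
The elements $u_m$ for $m\geq 1$ freely generate a free subgroup of
$F$.
\end{lemma}

\begin{proof}
The group $F$ is free on $a$ and $ba$, so the elements
$v_m=a^m(ba)a^{-m}$ freely generate a free subgroup.  One checks that
$u_m=v_mv_{m-1}\cdots v_1$.
\end{proof}

For $1\leq r\leq 5$ let
\[S_r=\{0\}\cup\{2^i3^j:(i,j)\in\Sigma_r\}.\]
Denote the elements $a_1,\ldots,a_l$ of $G(S_r)$ by
$a_{r,1},\ldots,a_{r,l}$.  Define $Q$ to be the free product of the
six groups $H,G(S_1),\ldots,G(S_5)$ amalgamated along $F$, where
$a=a_{r,1}$ and $b=a_{r,2}$ for each $r$.  This is legitimate by the
first part of Lemma~\ref{lemcycles}.

\begin{proposition}\label{propq}
The group $Q$ acts freely and cocompactly on an acyclic 3-dimensional
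CW-complex.
\end{proposition}

\begin{proof}
View $Q$ as the fundamental group of a graph of groups in the shape of
a star, with $H$ at the centre.  The group $H$ acts freely and
cocompactly on a contractible 3-complex, each $G(S_r)$ on an acyclic
2-complex, and each edge group $F$ on a tree.  Choose $F$-equivariant
cellular maps from this tree to the other complexes, and form the
corresponding tree of spaces over the Bass--Serre tree.  It is a free
cocompact $Q$-complex of dimension three, and it is acyclic by the
Mayer--Vietoris sequence.
\end{proof}

Let $N$ be the free $\zz Q$-module with basis $y,z$.  Identify the
generators of $V$ with elements of $N$ by setting
\[y_{ij}=(u_1-1)\,g_{ij}^{-1}y,\qquad z_{ij}=(u_1-1)\,g_{ij}^{-1}z,\]
and let $W$ be the submodule that they generate.

\begin{lemma}\label{lemw}
The module $W$ is free on the elements $y_{ij}$ and $z_{ij}$, so that
$W\cong\zz Q\otimes V$.  The quotient $N/W$ is free abelian.
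\end{lemma}

\begin{proof}
Let $U$ be the subgroup generated by the elements $u_m$ with
$m=2^i3^j$.  By Lemma~\ref{lemfree}, its augmentation ideal is a free
$\zz U$-module on the elements $u_m-1$.  Hence these elements are a
basis for the left ideal of $\zz Q$ that they generate, and the
quotient by this ideal is $\zz[Q/U]$.  By~\eqref{eqconj}, $y_{ij}$ and
$z_{ij}$ are unit multiples of $(u_m-1)y$ and $(u_m-1)z$.  Both claims
follow.
\end{proof}

Define elements of $N$ by
\[\phi_1=t^{-1}y-y,\qquad \phi_r=s^{-1}z-z-(r-3)y\quad(r=2,3,4),\qquad
\phi_5=z.\]
Since $s$ and $t$ commute, $(u_1-1)g_{ij}^{-1}\phi_r=e_r(i,j)$.
By~\eqref{eqconj} this can be rewritten as
\begin{equation}\label{eqpattern}
(u_m-1)\phi_r=g_{ij}\,e_r(i,j),\qquad\hbox{where }m=2^i3^j.
\end{equation}

Now let $P$ be the free $\zz Q$-module with basis $\epsilon_{r,h}$ for
$1\leq r\leq 5$ and $1\leq h\leq l$, and let $P'$ be the free module
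with basis $w_1,\ldots,w_5$.  Define $\partial:P\rightarrow P'$ and
$\psi:P\rightarrow N$ by
\[\partial\epsilon_{r,h}=(a_{r,h}-1)w_r,\qquad
\psi\epsilon_{r,h}=\begin{cases}(a_{r,h}-1)\phi_r&\hbox{if
$h=1,2$,}\\ 0&\hbox{if $h>2$.}\end{cases}\]
Let $M$ be the cokernel of $\beta=(\psi,\partial):P\rightarrow N\oplus
P'$.  This module has seven generators and $5l$ relations.

\begin{theorem}\label{thmmodule}
As an abelian group, $M$ is the direct sum of $B\om$ and a countable
free abelian group.  If the relators are linearly independent, then
$\beta$ is injective.
\end{theorem}

\begin{proof}
The map $\partial$ is the direct sum of the five maps induced up to
$Q$ from the maps in Lemma~\ref{lemcycles}.  Induction is exact, so
$\ker\partial$ is free on the cycles $\rho_{r,m}$, for $1\leq r\leq 5$
and $m\in S_r-\{0\}$.  Only the first two terms of $\rho_{r,m}$
contribute to its image under $\psi$.  If $m=2^i3^j$,
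then~\eqref{eqpattern} gives
\[\psi(\rho_{r,m})=(a^m-1)\phi_r+a^m(b^m-1)\phi_r=(u_m-1)\phi_r
=g_{ij}\,e_r(i,j).\]
Thus the elements $g_{ij}^{-1}\rho_{r,m}$ form a basis for
$\ker\partial$, and $\psi$ sends this basis to the family of relators
in $V\subseteq W$.  By Lemma~\ref{lemw} it follows that
\[W/\psi(\ker\partial)\cong\zz Q\otimes B\cong B\om.\]
If the relators are linearly independent, it also follows that $\psi$
is injective on $\ker\partial$, which means that $\beta$ is injective.

The intersection of $N$ with the image of $\beta$ is
$\psi(\ker\partial)$.  So we have exact sequences
\begin{gather*}
0\rightarrow W/\psi(\ker\partial)\rightarrow N/\psi(\ker\partial)
\rightarrow N/W\rightarrow 0,\\
0\rightarrow N/\psi(\ker\partial)\rightarrow M\rightarrow
\coker\partial\rightarrow 0.
\end{gather*}
The group $N/W$ is free abelian by Lemma~\ref{lemw}.  So is
$\coker\partial$, which is the direct sum of the permutation modules
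$\zz[Q/\langle a_{r,1},\ldots,a_{r,l}\rangle]$.  Hence both sequences
split as sequences of abelian groups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmb}]
Given $B$, use Lemma~\ref{lemgrid} to choose the sets $\Sigma_r$ so
that the relators are linearly independent.  By
Proposition~\ref{propq} and Theorem~\ref{thmmodule}, the group $Q$ and
the module $M$ satisfy the hypotheses of Corollary~\ref{correal}.  We
obtain a group $G$ of type $FP$ whose cohomology with group ring
coefficients is concentrated in degree three, where it is
\[M\om\oplus\zz\om\cong B\om\oplus\zz\om.\]
For $n>3$, replace $G$ by $G\times\zz^{n-3}$.  If $B$ is torsion-free,
then $G$ is a duality group by Theorem~\ref{thmbe}.  Conversely, every
dualizing module is countable and torsion-free, and these properties
pass to direct summands.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmc}]
Use Lemma~\ref{lemgrid} to choose recursive sets $\Sigma_r$.  By
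Theorem~\ref{thmleary}(4), the finitely generated group $Q$ is
recursively presented.  By Higman's theorem it embeds in a finitely
presented group~\cite{higman}, and by~\cite{OAI} every finitely
presented group embeds in a group of type $F_\infty$.  So $Q\leq Q'$
for some $Q'$ of type $F_\infty$.

The module $M'=\zz Q'\otimes_QM$ is finitely presented, and $B$ is a
direct summand of its underlying abelian group.  Apply
Proposition~\ref{propreal} to $Q'$ and $M'$, taking $X$ to be a Cayley
graph of $Q'$.  The resulting group $G=\Gamma_L$ is of type $F_\infty$
by Proposition~\ref{propfinite}.  By Theorem~\ref{thmcohom}, $M'$ is a
direct summand of $H^3(G;\zz G)$, and hence so is $B$.
\end{proof}

\section{Closing remarks}\label{secclose}

Our results say nothing about degree two.  We do not know whether
$H^2(G;\zz G)$ is free abelian for every finitely presented group $G$,
or even for every 2-dimensional duality group.  In
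Proposition~\ref{propreal} the presentation of $M$ is carried by the
1-cells and 2-cells of $L$, and this is what places $M$ in degree
three.

The groups in Theorem~\ref{thmc} are not claimed to have finite
cohomological dimension.  We have not decided whether every
recursively presented torsion-free abelian group is a direct summand
of the dualizing module of a finitely presented duality group.  The
case of $\qq$ would already be interesting.

Finally, Theorem~\ref{thmb} identifies the possible direct summands of
dualizing modules, but not the modules themselves.  Our examples always
have a free summand of infinite rank, which comes from the free
abelian subgroups $A_\sigma$.  We do not know whether a dualizing
module can be divisible.

\end{document}
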